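\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{facts}[theorem]{Facts}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{defns}[theorem]{Definitions}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bal}{\boldsymbol{\alpha}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\DF}{\operatorname{DF}}
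\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title{Digit and block frequencies of $\beta$-expansions in algebraic bases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11A63, Secondary 11J87, 37B10, 68R15}

\begin{abstract}
Boyland, de Carvalho and Hall proved that the set $\DF(\beta)$ of digit
frequencies of $\beta$-expansions is a polytope with rational vertices
for Lebesgue almost every~$\beta$. We prove that it is such a polytope
for every algebraic $\beta>1$; that the same is true of the frequencies
of blocks of any length; and that the bases for which this fails have
packing dimension zero. For single digits and $k\ge3$, the non-polytope
bases in $(k-1,k)$ have logarithmic Hausdorff dimension exactly~$k$, and
we determine all extreme points of their frequency sets. The main tool
is a theorem on expansions of algebraic numbers in arbitrary algebraic
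bases: they are eventually periodic or have superlinear complexity.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Frequency sets}
Given $\beta>1$, put $k=\lceil\beta\rceil$ and
$f_\beta(x)=\beta x\bmod 1$. The (greedy) \emph{$\beta$-expansion} of
$x\in[0,1]$ is the sequence $d_\beta(x)\in\{0,\ldots,k-1\}^\N$ with
entries $\lfloor\beta f_\beta^j(x)\rfloor$, $j\ge0$; for integer~$\beta$
we take all the digits of $d_\beta(1)$ to be $k-1$. If each word of
length~$\ell$ occurs in a sequence with a limiting frequency, these
frequencies form a vector in $\R^{k^\ell}$, the \emph{$\ell$-block
frequency} of the sequence. Let $\DF_\ell(\beta)$ be the set of all
$\ell$-block frequencies of sequences $d_\beta(x)$. Thus
$\DF(\beta)=\DF_1(\beta)$ is the \emph{digit frequency set}. By a
\emph{rational polytope} we mean the convex hull of finitely many
rational points.

\subsection{Which bases give polytopes?}
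Boyland, de Carvalho and Hall~\cite{BCH} showed that $\DF(\beta)$ is
compact and convex, and that for $k\ge3$ the set
\[
\cX_k=\{\beta\in(k-1,k)\,:\,\DF(\beta)\text{ is not a rational polytope}\}
\]
consists of the buried points of a Cantor set and has Lebesgue measure
zero (Theorems~45 and~49 of~\cite{BCH}). For $\beta\in\cX_k$ there are
infinitely many extreme points, and $d_\beta(1)$ is one of the
\emph{infimax sequences} of~\cite{lex}. This leaves open whether a
rational or algebraic number can belong to~$\cX_k$. Markov partitions
dispose of the bases for which the orbit of~$1$ is finite, but no
non-integer rational is of this kind.

For $k=2$ and $\ell=1$ the answer is known. The frequency set is an
interval, which has an irrational endpoint only when $d_\beta(1)$ is
Sturmian, and Chi and Kwon~\cite{CK} proved that $\beta$ is then
transcendental. Laurent and Nogueira~\cite{LN} proved a parallel result
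for contracted rotations, together with the fact that the parameters
with irrational rotation number have Hausdorff dimension zero. Janson
and \"Oberg~\cite{JO} located the critical gauge of that parameter set
between $|\log t|^{-1}$ and $|\log t|^{-2}$. More recently Huang,
Jenkinson, Xu and Zhang~\cite{HJXZ} showed that the $\beta$-shifts
without typical periodic optimization, a related exceptional class,
correspond to a dense set of bases of packing dimension zero.

\subsection{Expansions of low complexity}
Write $p_w(n)$ for the number of distinct subwords of length~$n$ of a
sequence~$w$, and say that $w$ has \emph{low complexity} if
$\liminf p_w(n)/n<\infty$. Adamczewski and Bugeaud~\cite{AB1} proved
that an irrational algebraic number cannot have an expansion of low
complexity in an integer base. Their method extends to Pisot and Salem
bases, but in other algebraic bases it needs repetitions which are long
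in terms of the Mahler measure of~$\beta$~\cite{AB2}. Results valid in
every algebraic base have been obtained for special classes of
sequences: automatic sequences~\cite{AF}, Sturmian and other
``echoing'' sequences~\cite{KLOSW}, sequences with large refined
Diophantine exponent~\cite{Ng}, and certain $S$-adic sequences with pure
discrete spectrum~\cite{SS}. Infimax sequences, by contrast, can
generate weakly mixing shifts~\cite{BR}. Moreover the sum that concerns
us is equal to~$1$, so that it would not be enough to know that it is
transcendental or lies in $\Q(\beta)$. We therefore prove a general
theorem, with no hypothesis on the algebraic number~$\beta$ and none on
the sequence beyond low complexity.

\subsection{Summary of results}
The statements below are proved in Theorems~\ref{thm:face},
\ref{thm:complexity}, \ref{thm:main} and~\ref{thm:size}.
\begin{itemize}
\item If $\beta>1$ is algebraic, then $\DF_\ell(\beta)$ is a rational
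  polytope for every $\ell\ge1$.
\item The bases for which some $\DF_\ell(\beta)$ is not a rational
  polytope form a set of packing dimension zero.
\item For $k\ge3$, the Hausdorff measure of $\cX_k$ in the gauge
  $|\log t|^{-s}$ is infinite if $s<k$ and zero if $s\ge k$.
\item For $\beta\in\cX_k$, all of the candidate extreme points
  of $\DF(\beta)$ found in~\cite{BCH} are extreme. This answers the
  first question in Remarks~34c) of that paper.
\item If $\beta>1$ and $x\in[0,1]$ are algebraic, then $w=d_\beta(x)$ is
  eventually periodic or satisfies $p_w(n)/n\to\infty$.
\end{itemize}

\subsection{Outline of the paper}
In Section~\ref{sec:infimax} the infimax sequences are arranged in a
binary tree, which is used to count them and to bound their complexity.
Section~\ref{sec:blocks} shows that block frequencies produce no
essentially new bifurcation sequences: if $\DF_\ell(\beta)$ is not a
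rational polytope, then $d_\beta(1)$ is the image under a substitution
of an infimax sequence over some finite alphabet.
Section~\ref{sec:algebraic}, which is independent of these two sections
apart from notation, treats expansions of low complexity. The results
are combined in Section~\ref{sec:application}.

\section{Infimax sequences}\label{sec:infimax}

\subsection{Notation and results from \protect\cite{BCH}}
We take $0\in\N$, order sequences lexicographically, and write $\sigma$
for the shift, $w[i,j)$ for the word $w_i\ldots w_{j-1}$, and
$\overline{W}$ for $WWW\ldots$. A \emph{substitution} sends each digit
to a non-empty word.

Let $w_\beta$ be the quasi-greedy expansion of~$1$: this is $d_\beta(1)$,
unless $d_\beta(1)=Wa\overline{0}$ with $a>0$, in which case it is
$\overline{W(a-1)}$. We use the following results of Parry~\cite{Parry}.
The sequence $w=w_\beta$ increases strictly with~$\beta$, starts with
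$k-1$, and satisfies $\sigma^jw\le w$ for all~$j$. The sums
$\sum_iw_{j+i}\beta^{-i-1}$ lie in $(0,1]$, and equal~$1$ for $j=0$. A
sequence is the $\beta$-expansion of a point of $[0,1)$ if and only if
all of its shifts are less than~$w$.

Put $d=k-1\ge1$. For $n\in\N$ let $\Lambda_n$ be the substitution
\[
i\mapsto i+1\quad(0\le i\le d-2),\qquad d-1\mapsto d\,0^{n+1},\qquad
d\mapsto d\,0^n.
\]
For an \emph{itinerary} $\bn\in\N^\N$, put
$\Lambda_{\bn,r}=\Lambda_{n_0}\circ\cdots\circ\Lambda_{n_r}$. The
corresponding \emph{infimax sequence} is
$S(\bn)=\lim_r\Lambda_{\bn,r}(\overline{d})$. We also put
$S(n_0\ldots n_r\infty)=\Lambda_{\bn,r}(d\,\overline{0})$. We call $\bn$
and $S(\bn)$ \emph{irrational} if $n_r\ne0$ for infinitely many~$r$.

\begin{facts}\label{facts}
These are Lemma~11, Theorem~45, Lemma~26 (with Section~2.2 and the proof
of Theorem~27), and Theorem~33 of~\cite{BCH}, combined with its
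Lemma~43. In b)--d) we assume $k\ge3$.
\begin{enumerate}[a)]
\item $S$ is strictly increasing when itineraries are given the reverse
  lexicographic order.
\item $\beta\mapsto w_\beta$ is a bijection from $\cX_k$ to the set of
  irrational infimax sequences.
\item Let $\beta\in\cX_k$ and $w_\beta=S(\bn)$. Let $\bal_r^{(i)}$ be
  the digit frequency of the word $\Lambda_{\bn,r}(i)$, let $A_r$ be the
  simplex with vertices $\bal_r^{(0)},\ldots,\bal_r^{(d)}$, and let
  $\cF_r$ be its face opposite $\bal_r^{(d)}$. The $A_r$ decrease to a
  simplex $A_\infty\subset\DF(\beta)$ of dimension at most $k-2$. There
  is an increasing sequence of sets $L_r$, each a finite union of
  rational simplices, such that $L_r\cup A_r$ is convex,
  $L_r\cap A_r=\cF_r$, and $L_r\subset\DF(\beta)\subset L_r\cup A_r$.
\item The extreme points of this set $\DF(\beta)$ are the first $d$
  standard basis vectors, the points $\bal_r^{(d-1)}$ for which
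  $n_{r+1},\ldots,n_{r+d-1}$ are not all zero, and some subset of the
  vertices of~$A_\infty$.
\end{enumerate}
\end{facts}

\subsection{The tree of frames}
\begin{defns}[Frame, $\sL$, $\sR$, $M$, $m$, $\mu$]
A \emph{frame} is a tuple $\omega=(C_0,\ldots,C_{d-1};B)$ of non-empty
words. Its \emph{children} are
\[
\sL\omega=(C_0,\ldots,C_{d-1};BC_0)\qquad\text{and}\qquad
\sR\omega=(C_1,\ldots,C_{d-1},BC_0;B).
\]
Write $b=|B|$ and $c_i=|C_i|$, let $M(\omega)$ and $m(\omega)$ be the
greatest and least of these $k$ lengths, and put
$\mu(\omega)=1/(b\,c_0\cdots c_{d-1})$.
\end{defns}

In this section all frames belong to the binary tree with root
$(0,\ldots,d-1;d)$. The moves $\sL^{n_0}\sR\ldots\sL^{n_r}\sR$, performed
from left to right, lead from the root to the frame
$(\Lambda_{\bn,r}(i))_{0\le i\le d}$. So irrational itineraries
correspond to the infinite paths which use both moves infinitely often.
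The sequence $S(\bn)$ is the limit of the words $B$ along its path. In
particular, for each frame on the path, it is a concatenation of the
words of that frame, starting with~$B$.

Since $\mu(\sL\omega)=\mu(\omega)b/(b+c_0)$ and
$\mu(\sR\omega)=\mu(\omega)c_0/(b+c_0)$, there is a probability
measure~$\mu$ on infinite paths giving mass $\mu(\omega)$ to those
through~$\omega$. Each move replaces one length by a greater one, so
\begin{equation}\label{eq:ratio}
\mu(\omega')/\mu(\omega)\le M(\omega)/M(\omega')
\qquad\text{whenever $\omega'$ is a descendant of $\omega$.}
\end{equation}
In particular $\mu$ has no atoms, and almost every path is irrational.

\begin{lemma}\label{lem:frames}
Let $\omega$ be a frame and $M=M(\omega)$.
\begin{enumerate}[a)]
\item $M\le b+c_0=M(\sL\omega)=M(\sR\omega)\le2M$.
\item Irrational infimax sequences whose paths pass through $\omega$
  have a common prefix of length at least~$M/2$.
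\item Two of them whose paths separate at $\omega$ differ within the
  first $5M$ digits, and the one whose path passes through $\sR\omega$
  is the greater.
\item For $n\ge1$, the irrational infimax sequences have at most
  $(4n)^k$ different prefixes of length~$n$.
\end{enumerate}
\end{lemma}
\begin{proof}
The inequalities $c_0\le\cdots\le c_{d-1}\le b+c_0$ hold at the root and
are preserved by both moves. This gives~a).

For b), write $\omega=\sR^{td+i}\omega'$, where $0\le i<d$ and $\omega'$
is the root or the result of a move~$\sL$. Then $M(\omega')=b$, so every
word $C_j$ of $\omega$ has the form $B^tC$ or $B^{t+1}C$ with $|C|\le b$.
Hence $M\le(t+2)b$, and the sequences all start with $B^{t+1}$.

For c), let $\omega$ be reached by
$\sL^{n_0}\sR\ldots\sL^{n_{r-1}}\sR\,\sL^n$, and let $C$ be the first
word of $\sR\omega$. By Facts~\ref{facts}a), the two sequences lie on
opposite sides of the pair
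\[
S(n_0\ldots n_{r-1}(n+1)\overline0)=\overline{BC_0}\ <\
B\overline{C}=S(n_0\ldots n_{r-1}\,n\,\infty).
\]
Once the prefix $B$ is removed, the members of this pair are distinct
periodic sequences with periods at most $2M$. By the theorem of Fine and
Wilf they then differ within $4M$ digits.

For d), consider the first frame on each path with $M(\omega)\ge2n$. It
has $M(\omega)<4n$ by~a), and so $\mu(\omega)>(4n)^{-k}$. There are
therefore at most $(4n)^k$ such frames, and b) applies.
\end{proof}

\begin{lemma}\label{lem:typical}
Along $\mu$-almost every path we have $\liminf m/M=0$ and
$\log m/\log M\to1$.
\end{lemma}
\begin{proof}
Fix $\epsilon>0$ and an integer $t>1/\epsilon$. At a frame with
$m/M\ge\epsilon$, the next $t$ moves are all $\sL$ with conditional
probability $b/(b+tc_0)\ge1/(1+t/\epsilon)$, and they lead to a frame
with $m/M<\epsilon$. So, almost surely, $m/M<\epsilon$ infinitely often.

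Now divide the path into maximal runs of equal moves, and let $M_j$ be
the value of $M$ at the end of the $j$th run. Given the path up to and
including the first move of this run, the probability that the rest of
the run multiplies $M$ by $j^2$ or more is at most $j^{-2}$,
by~\eqref{eq:ratio}. By the Borel--Cantelli lemma, almost surely
$M_j\le2j^2M_{j-1}$ for all large~$j$.

Any $2d$ consecutive runs replace every word of the frame, and by
Lemma~\ref{lem:frames}a) each new word is at least as long as all
earlier ones. Hence $m\ge M_j$ from the end of run $j+2d$ onwards, and
$M_{j+2d+1}\ge2M_j$. So $M_j$ grows at least exponentially, whereas
$M/m\le M_{j+2d+1}/M_j\le j^{O(1)}$ during run $j+2d+1$.
\end{proof}

\subsection{Complexity}
For $k=3$ the infimax sequences code the interval translation maps of
Bruin and Troubetzkoy~\cite{BT}, whose complexity is known to be linear.
We need the following weaker statement for all~$k$.

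\begin{lemma}\label{lem:low}
If $\bn$ is irrational and $\theta$ is a substitution, then
$\theta(S(\bn))$ has low complexity.
\end{lemma}
\begin{proof}
Since $p_{\theta(w)}(n)\le p_w(n)\max_i|\theta(i)|$, it is enough to
treat $S(\bn)$. Write $B_r=\Lambda_{\bn,r}(d)$ and
$D_r=\Lambda_{\bn,r}(d-1)$. For $r\ge d$ the frame
$\omega_r=(\Lambda_{\bn,r}(i))_i$ is $(D_{r-d+1},\ldots,D_r;B_r)$, and
\[
B_r=B_{r-1}D_{r-d}^{\,n_r},\qquad D_r=B_{r-1}D_{r-d}^{\,n_r+1}.
\]
The lengths $|D_r|=M(\omega_r)$ are non-decreasing and unbounded.

Take any $r\ge2d$ with $n_r\ne0$, and put $n=|D_{r-d}|$. Every word of
$\omega_r$ has length at least~$n$. By the recurrences, it is also a
product of at most $k$ powers of the words
$B_{r-d},D_{r-2d+1},\ldots,D_{r-d}$, which have length at most~$n$. A
subword of $S(\bn)$ of length $n$ therefore lies in one of $k^2$ words,
each a product of at most $2k$ such powers. Each power contains at most
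$n$ distinct subwords of length~$n$, and each junction is crossed by at
most~$n$. So $p_{S(\bn)}(n)\le4k^3n$.
\end{proof}

\subsection{The limiting simplex is a face}
\begin{theorem}\label{thm:face}
Let $k\ge3$ and $\beta\in\cX_k$. Then $A_\infty$ is a face of
$\DF(\beta)$. Consequently the subset in Facts~\ref{facts}d) consists of
all the vertices of~$A_\infty$.
\end{theorem}
\begin{proof}
The vectors which count the digits of the words $\Lambda_{\bn,r}(i)$
form a basis of $\Z^k$. Let $(x_0,\ldots,x_{d-1},y)$ be coordinates in
this basis, and write $y_r$ for the integral linear form~$y$. It
vanishes on $\cF_r$ and has the value $1/|B_r|$ at $\bal_r^{(d)}$.

We have $y_r\le0$ on $L_r$. Indeed, the segment from a point of $L_r$ to
$\bal_r^{(d)}$ is covered by the closed sets $L_r$ and $A_r$, so it
meets $\cF_r$. Thus $y_r\le1/|B_r|$ on $\DF(\beta)$, while $y_r\ge0$ on
$A_\infty$.

Suppose that $t\bal+(1-t)\bal'\in A_\infty$, where $0<t<1$,
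$\bal,\bal'\in\DF(\beta)$, and $\bal\notin A_\infty$. Then $\bal$ lies
in some $L_{r_0}$. It is therefore a positive combination of finitely
many integer vectors on which $y_r\le0$ for all $r\ge r_0$. So there is
$c>0$ such that, for each $r\ge r_0$, either $y_r(\bal)=0$ or
$y_r(\bal)\le-c$. Since $t\,y_r(\bal)\ge-1/|B_r|\to0$, we have
$y_r(\bal)=0$ for all large~$r$.

On passing from $r$ to $r+1$, the coordinates become
$(x_1,\ldots,x_{d-1},\,x_0-ny,\,(n+1)y-x_0)$, where $n=n_{r+1}$. If the
last coordinate is zero both before and after, then $x_0=0$ and the new
coordinates are $(x_1,\ldots,x_{d-1},0,0)$. After $d$ such steps we
obtain $\bal=0$, a contradiction.
\end{proof}

\section{Block frequency sets of symbolic $\beta$-shifts}\label{sec:blocks}

\subsection{Preliminaries}
Consider a finite strongly connected graph with edges labelled by
digits. The $\ell$-block frequencies of the labels of its infinite paths
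form a rational polytope: apply \cite[Theorem~3.4]{Z} to the graph of
paths of length~$\ell$. Each point of this polytope is realised by a
path which starts at any given vertex and uses every edge infinitely
often, since detours inserted sufficiently rarely do not alter
frequencies.

\begin{defns}[Loop, $\cL_N$, $Q_N$, $X_N$]
Let $w=w_\beta$. A \emph{loop} is a word $w[0,j)\,a$, where $j\ge0$ and
$a$ is a digit with $a<w_j$. Let $\cL_N$ be the set of loops of length at
most~$N$. For fixed~$\ell$, let $Q_N$ be the set of $\ell$-block
frequencies of infinite concatenations of words of $\cL_N$, which is a
rational polytope. Let $X_N$ be the set of sequences all of whose
subwords of length $N$ are at most $w[0,N)$.
\end{defns}

Since $\sigma^iw\le w$ for all~$i$, every shift of an infinite
concatenation of loops is less than~$w$. So such a concatenation is a
$\beta$-expansion. Conversely, every $\beta$-expansion lies in $X_N$ or
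ends in~$\overline0$. Note also that, for $1\le j\le N$, each element of
$X_N$ is a concatenation of words of $\cL_j\cup\{w[0,j)\}$.

\begin{lemma}\label{lem:sofic}
If $w_\beta$ is eventually periodic, then every $\DF_\ell(\beta)$ is a
rational polytope.
\end{lemma}
\begin{proof}
Take the distinct shifts of $w=w_\beta$ as vertices. From $\sigma^jw$
draw an edge labelled $w_j$ to $\sigma^{j+1}w$, and an edge labelled $a$
to $w$ for each $a<w_j$. This graph is finite and strongly connected.
Every $\beta$-expansion labels a path from~$w$, or has the same frequency
as $\overline0$. A path from $w$ which uses every edge infinitely often
is labelled by a concatenation of loops.
\end{proof}

\subsection{Greedy presentations}
\begin{defn}[Greedy presentation]
Consider a finite directed graph with a root~$o$, in which the edges
leaving each vertex are linearly ordered. Each edge $e$ has a
\emph{cost} $g(e)$ in a totally ordered abelian group, and a
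\emph{label}, which is a word. We require that the last edge $f$
leaving~$o$ is the only edge of negative cost, and that a label can be
empty only if its edge goes to $o$ from another vertex.

The \emph{greedy path} starts at $o$ with credit zero. At each vertex it
takes the first edge whose cost is strictly less than the current
credit, and subtracts this cost from the credit. If the path continues
for ever and has label~$w$, we call the graph a \emph{greedy
presentation} of~$w$.
\end{defn}

The credit is never negative, and the greedy path starts with~$f$.

\begin{lemma}\label{lem:induction}
If $w$ has a greedy presentation and is not eventually periodic, then
$w=\theta(S(\bn))$ for a substitution $\theta$ and an irrational infimax
sequence $S(\bn)$ over some finite alphabet.
\end{lemma}
\begin{proof}
Let $u$ be the terminal vertex of $f$, and $e$ the first edge
leaving~$u$. We have $e\ne f$, since $w$ is not periodic. Let $fe$ denote
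a new edge from $o$ to the terminal vertex of $e$, whose label and cost
are those of the path $f,e$. In each of the following cases we obtain
another greedy presentation of~$w$.
\begin{enumerate}[a)]
\item If $g(fe)<0$, replace $f$ by $fe$. This is legitimate because the
  credit after $f$ is at least $-g(f)>g(e)$, so that $f$ is always
  followed by~$e$.
\item If $g(fe)\ge0$, delete $e$ and insert $fe$ immediately before $f$
  in the order at~$o$. To justify this, merge each consecutive pair $f,e$
  of the greedy path into $fe$. At every vertex of the merged path the
  credit is at most $g(e)$: this is true initially and after an unmerged
  $f$, and the other edges do not increase the credit. So $e$ never
  occurs unmerged. Moreover an edge $f$ taken with credit $x$ is merged
  exactly when $g(fe)<x$. The merged path is therefore the greedy path
  of the new graph.
\end{enumerate}

Start from a presentation with as few edges as possible leaving vertices
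other than~$o$, and repeat this operation indefinitely. By minimality,
b) occurs only when $u=o$. So the edges leaving other vertices never
change, and nor does the number $d$ of edges other than $f$ which
leave~$o$. The label of $f$ is always a prefix of~$w$. When $u\ne o$,
successive operations extend $f$ along first edges. This must bring it
back to~$o$, as $w$ is not eventually periodic. In particular $d\ge1$.

For an edge $e'$ leaving $o$, define a word $\widehat{e'}$ as follows.
If following first edges from the end of $e'$ leads to~$o$, it is the
label of $e'$ together with this continuation, stopped as soon as $o$ is
reached. Otherwise it is just the label of~$e'$. At each stage at which
$u=o$, the edges $e_0,\ldots,e_{d-1},f$ leaving $o$ give a frame
$(\widehat e_0,\ldots,\widehat e_{d-1};\widehat f)$. From one such stage
to the next this frame changes by $\sL$ in case~a), and by $\sR$ in
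case~b).

If all moves after some frame were $\sL$, then $w$ would be
$B\overline{C_0}$. If they were all $\sR$, then after $td$ of them $f$
would go from $o$ to $o$ with label $B$, and all the other labels at $o$
would start with $B^t$; so $w$ would be $\overline B$. Both moves
therefore occur infinitely often, and they define an irrational
itinerary~$\bn$. Let $\theta$ send the digits $0,\ldots,d$ to the words
of the first frame. Then $w$ has the prefixes
$\theta(\Lambda_{\bn,r}(d))$, so $w=\theta(S(\bn))$.
\end{proof}

\subsection{Reduction to infimax sequences}
The function $V$ in the next proof is a sub-action in the sense of
ergodic optimization.

\begin{theorem}\label{thm:structure}
Let $\ell\ge1$, and suppose that $w=w_\beta$ is not eventually periodic.
Then at least one of the following holds.
\begin{enumerate}[a)]
\item There is a rational polytope $Q$ with $\DF_\ell(\gamma)=Q$ for all
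  $\gamma$ in a neighbourhood of~$\beta$.
\item $w=\theta(S(\bn))$ for a substitution $\theta$ and an irrational
  infimax sequence over some finite alphabet.
\end{enumerate}
\end{theorem}
\begin{proof}
Suppose first that, for some $N>\ell$, all $\ell$-block frequencies of
elements of $X_N$ lie in~$Q_N$. Then $\DF_\ell(\gamma)=Q_N$ whenever
$w_\gamma$ starts with $w[0,N)$. This is so for all $\gamma$ near
$\beta$, because the $f_\beta$-orbit of $1$ avoids~$0$. Thus a) holds.

Otherwise, for each $N>\ell$, we can separate one of these frequencies
from~$Q_N$. That is, there is a real function $\phi$ on the words of
length $\ell$ whose average is at most $0$ along every periodic
concatenation of words of $\cL_N$, but is positive along some element
of~$X_N$. We use these functions to construct a greedy presentation
of~$w$; Lemma~\ref{lem:induction} then gives~b).

Call words of length $\ell$ \emph{states}, and put $P=w[0,\ell)$. For a
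state $u$ and a word $U$, let $u\cdot U$ be the last $\ell$ digits of
$uU$, and let $\phi(u,U)$ be the sum of $\phi$ over the $|U|$ blocks of
$uU$ which end in~$U$. If $E$ is a concatenation of words of $\cL_N$ and
$u\cdot E=u$, then $\phi(u,E)\le0$. We can therefore define
\[
V(u)=\max_E\phi(u,EP),\qquad\psi(u,U)=\phi(u,U)+V(u\cdot U)-V(u),
\]
where $E$ runs over finite, possibly empty, concatenations of words
of~$\cL_N$. Then $\psi(u,UU')=\psi(u,U)+\psi(u\cdot U,U')$, and the
definition of $V$ gives
\begin{equation}\label{eq:signs}
\psi(u,U)\le0\quad(U\in\cL_N),\qquad\psi(u,P)\le V(P).
\end{equation}
For $j\ge\ell$ put $u_j=w[j-\ell,j)$ and $x_j=V(P)+\psi(P,w[\ell,j))$.
We claim that, for $\ell\le j<N$,
\begin{equation}\label{eq:greedy}
x_j>0,\qquad\text{and}\qquad x_j+\psi(u_j,a)\le0\quad\text{for each digit }a<w_j.
\end{equation}
By \eqref{eq:signs}, $\psi(u,w[0,j))\le x_j$ for every state~$u$. If
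$x_j\le0$, then $\psi(u,\cdot)\le0$ on $\cL_j\cup\{w[0,j)\}$ for
every~$u$, and $\phi$ cannot have positive average along an element
of~$X_N$. This proves the first inequality. For the second, let $E$
attain the maximum which defines $V(u_j\cdot a)$. Then
$x_j+\psi(u_j,a)=\phi(P,w[\ell,j)aEP)$. This is the sum of $\phi$ over one
period of $\overline{w[0,j)aE}$, which is a periodic concatenation of
words of~$\cL_N$.

Now pass to the ultraproduct over $N$, with respect to a non-principal
ultrafilter. We obtain $V$, $\psi$ and $x_j$ with values in a totally
ordered abelian group, satisfying \eqref{eq:signs} for all loops and
\eqref{eq:greedy} for all $j\ge\ell$. Furthermore
\begin{equation}\label{eq:return}
x_{j+\ell}>x_\ell\qquad\text{whenever $j\ge1$ and $w[j,j+\ell)=P$.}
\end{equation}
To see this, let $i\ge\ell$ be the first index at which $\sigma^jw$
differs from~$w$. Then $a=w_{j+i}<w_i$, and \eqref{eq:greedy} gives
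$0<x_{j+i+1}=x_{j+\ell}-x_\ell+x_i+\psi(u_i,a)\le x_{j+\ell}-x_\ell$.

Take as vertices the states and a root~$o$. The only edge leaving $o$
goes to $P$, with label $P$ and cost $-V(P)=-x_\ell<0$. From a state $u$
there is an edge to $u\cdot U$, with label $U$ and cost $-\psi(u,U)$, for
each $U\in\cL_\ell$. These edges are ordered lexicographically, and are
followed by an edge to $o$ with empty label and cost $V(P)-\psi(u,P)$. By
\eqref{eq:signs}, edges leaving states have non-negative cost.

The factorisation of $w$ into words of $\cL_\ell\cup\{P\}$ defines a path
from $o$ with label~$w$. When this path is at a state, having read
$w[0,j)$, its credit is $x_j>0$. When it returns to $o$ its credit is
positive by~\eqref{eq:return}. So it can afford each edge that it takes.
Finally, suppose that the loop $w[0,i)a$ precedes the edge which the path
takes at position $j\ge\ell$. Then $w[j,j+i)=w[0,i)$ and $a<w_{j+i}$, so
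taking this loop would leave the credit
$x_{j+i}+\psi(u_{j+i},a)\le0$. The path is therefore the greedy path.
\end{proof}

\section{Expansions of low complexity in algebraic bases}\label{sec:algebraic}

The aim of this section is to show that if a power series of low
complexity sums to an algebraic number at one place of a number field,
then it has the same sum at all the other places where its argument has
absolute value less than~$1$.

\subsection{Preliminaries}
Let $K$ be a number field. Its absolute values $|\cdot|_v$ are normalised
so that the product formula holds and $h(y)=\sum_v\log^+|y|_v$ is the
absolute logarithmic height. Liouville's inequality says that
$\bigl|\log|y|_v\bigr|\le h(y)$ for $y\ne0$. We use the Subspace Theorem
of Schmidt and Schlickewei in the following form \cite[Chapter~7]{BG}.

\begin{theorem}[Subspace Theorem]
Let $\cS$ be a finite set of places of $K$ containing the archimedean
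ones, and let $\epsilon>0$. For each $u\in\cS$, let
$\lambda_{u,1},\ldots,\lambda_{u,M}$ be independent linear forms
on~$K^M$. Then the non-zero vectors $\bx$ of $\cS$-integers with
\[
\prod_{u\in\cS}\prod_{i=1}^M|\lambda_{u,i}(\bx)|_u\le H(\bx)^{-\epsilon},
\qquad\text{where }H(\bx)=\prod_u\max_i|x_i|_u,
\]
lie in finitely many proper subspaces of $K^M$.
\end{theorem}

Fix $z\in K^\times$, and call a place $v$ \emph{small} if $|z|_v<1$. We
assume that there is a small place. Fix also an infinite set
$\cN\subset\N$ and a non-principal ultrafilter on it. Limits in $n$, and
the phrase ``almost all~$n$'', will refer to this ultrafilter, and
sequences which agree for almost all $n$ are identified.

Let $\cK$ be the field of sequences $y=(y_n)_{n\in\cN}$ in $K$ with
$h(y_n)=O(n)$. For each small place $v$,
\[
\nu_v(y)=\lim_n\frac{\log|y_n|_v}{n\log|z|_v}
\]
is a valuation on $\cK$ which is trivial on $K$. It is finite for
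$y\ne0$, by Liouville's inequality.

Let $G$ be the group of integer sequences $g$ with $g_n=O(n)$, and put
$\rho(g)=\lim_ng_n/n$. Let $R\subset\cK$ be the ring spanned over $K$ by
the \emph{monomials} $z^g=(z^{g_n})$, $g\in G$. If $g-g'$ is a constant,
then $z^g$ and $z^{g'}$ are proportional. If not, then
$g_n-g'_n\to\pm\infty$. So in a non-trivial combination of monomials
whose exponents are distinct in $G/\Z$, the term with least exponent
dominates at every small place. It follows that such monomials are
linearly independent over~$K$, and that $\nu_v$ of the combination is the
least $\rho(g)$ occurring in it. In particular \emph{the restriction of
$\nu_v$ to $R$ does not depend on the small place~$v$}. We denote it
by~$\ord$.

\begin{defns}[Sparse series, null]
A \emph{sparse series} is a finite or infinite formal sum
$F=\sum_la_lz^{g_l}$, with $a_l\in K$ and $g_l\in G$, in which the number
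of $l$ with $\rho(g_l)<t$ is $O(t)$ for $t\ge1$. Write $F^{<t}\in R$ for
the sum of these terms. The series is \emph{null} if $F^{<t}=0$ for
all~$t$.
\end{defns}

\subsection{Linear relations between sparse series}
The next lemma is an analogue of the lifting theorems of Mahler's
method~\cite{AF}. Two devices in its proof come from Corvaja and
Zannier: multiplying an approximation by many monomials~\cite{CZ1}, and
choosing linear forms adapted to a filtration by order of
vanishing~\cite{CZ2}.

\begin{lemma}\label{lem:lifting}
Let $b_1,\ldots,b_m\in\cK$ be linearly independent over~$R$, let
$F_1,\ldots,F_m$ be sparse series, and let $v$ be a small place. If
$\nu_v(\sum_ib_iF_i^{<t})\to\infty$ as $t\to\infty$, then every $F_i$ is
null.
\end{lemma}
\begin{proof}
Multiplying the $F_i$ by a common monomial, we can assume that all their
exponents have $\rho\ge1$. Multiplying the $b_i$ by a common sequence of
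positive integers of size $e^{O(n)}$, we can assume that their terms are
algebraic integers. Suppose that $F_m$ is not null. Then
$\ord F_m^{<t}$ has a constant finite value $\tau$ for large~$t$.

Let $\Gamma\subset G/\Z$ be the monoid generated by the exponents $g_l$
of all the $F_i$, and fix a representative in $G$ of each of its
elements. Let $N(t)$ be the number of $\gamma\in\Gamma$ with
$\rho(\gamma)<t$, and put $N^*(D)=\sum_{t=1}^DN(t)$. By sparseness, for
every $\epsilon>0$,
\[
\sum_{\gamma\in\Gamma}e^{-\epsilon\rho(\gamma)}\le
\prod_l\bigl(1-e^{-\epsilon\rho(g_l)}\bigr)^{-1}<\infty.
\]
So $N$ and $N^*$ grow subexponentially. Since
$N(D)=N^*(D)-N^*(D-1)$, it follows that
\begin{equation}\label{eq:unbounded}
N^*(D)/N(D)\quad\text{is unbounded.}
\end{equation}

Fix a positive integer~$D$. Below, $A$ and $A'$ denote constants
independent of~$D$. The elements $z^\gamma b_i$ with $\gamma\in\Gamma$
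and $\rho(\gamma)<D$ are linearly independent over~$K$. Let $Y$ be their
span, which has dimension $M=mN(D)$. Choose $T$ so large that the
elements $f_i=F_i^{<T}$ satisfy $\ord f_m=\tau$ and
$\nu_v(\sum_if_ib_i)\ge D$. For $y=\sum_iq_ib_i\in Y$ we have
$\ord q_i\ge0$ and
\[
f_m\,y=\sum_{i<m}(f_mq_i-f_iq_m)\,b_i+q_m\sum_if_ib_i.
\]
For integers $0\le t\le D$, let $Y_t\subset Y$ be the subspace on which
$\ord(f_mq_i-f_iq_m)\ge t$ for all $i<m$. These expressions are
combinations of the monomials $z^\gamma$ with $\gamma\in\Gamma$, so
$Y_t$ has codimension at most $(m-1)N(t)$. The displayed identity shows
that $\nu_v\ge t-A$ on $Y_t$. A basis $y_1,\ldots,y_M$ of $Y$ adapted to
the filtration $Y=Y_0\supset\cdots\supset Y_D$ therefore satisfies
\[
\sum_{a=1}^M\nu_v(y_a)\ge\sum_{t=1}^D\dim Y_t-AM\ge DM-(m-1)N^*(D)-AM.
\]
On the other hand, using $\rho<\lfloor\rho\rfloor+1$,
\[
m\sum_{\rho(\gamma)<D}\rho(\gamma)\le m\sum_{t=1}^D\bigl(N(D)-N(t)\bigr)+M
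=DM-mN^*(D)+M.
\]
Subtracting,
\begin{equation}\label{eq:gain}
\sum_a\nu_v(y_a)-m\sum_{\rho(\gamma)<D}\rho(\gamma)\ge N^*(D)-(A+1)M.
\end{equation}

Let $\cS$ consist of the archimedean places and those at which
$|z|_u\ne1$. Let $\bx_n\in K^M$ be the vector of $n$th terms of the
elements $z^\gamma b_i$. Its entries are $\cS$-integers, and
$\log H(\bx_n)=O(n)$. At $v$ take the linear forms which express the
$y_a$ in terms of the $z^\gamma b_i$, and at the other places of $\cS$
take the coordinate forms. Let $\Pi_n$ be the double product of the
Subspace Theorem, evaluated at~$\bx_n$. By the product formula,
\[
\prod_{u\in\cS\setminus\{v\}}|z^{\gamma_n}b_{i,n}|_u\le
|z|_v^{-\gamma_n}\,e^{h(b_{i,n})}.
\]
Hence \eqref{eq:gain} gives
\[
\lim_n\frac{\log\Pi_n}{n}\le A'M-\bigl|\log|z|_v\bigr|\,\bigl(N^*(D)-(A+1)M\bigr).
\]
By \eqref{eq:unbounded} we can choose $D$ to make this negative. There is
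then $\epsilon>0$ with $\Pi_n\le H(\bx_n)^{-\epsilon}$ for almost
all~$n$. By the Subspace Theorem, a single proper subspace of $K^M$
contains $\bx_n$ for almost all~$n$. This contradicts the linear
independence of the $z^\gamma b_i$ over~$K$.
\end{proof}

\subsection{Passing from one place to another}
\begin{lemma}\label{lem:transfer}
Let $w$ be a bounded integer sequence of low complexity, and let
$\xi\in K$. If $\sum_jw_jz^j$ converges to $\xi$ at one small place, then
it converges to $\xi$ at every small place.
\end{lemma}
\begin{proof}
Write $p=p_w$. If $p(n')=O(n')$, then the increment $p(n+1)-p(n)$ is
$O(1)$ for some $n$ between $n'/2$ and~$n'$. So there are $s\ge0$ and an
infinite set $\cN$ on which $p(n)=O(n)$ and $p(n+1)-p(n)=s$.

Fix $n\in\cN$. For each subword $U$ of $w$ of length $n$, choose a
\emph{preferred} extension $Ua$ which is also a subword of~$w$. If there
is an extension with a period at most $n/2$, choose that one. There
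cannot be two such: if $Ua$ and $Ua'$ have periods $q,q'\le n/2$, then
$a=U_{n-q}=U_{n-q-q'}=U_{n-q'}=a'$. Exactly $s$ subwords of length $n+1$
are not preferred. Let $J_1,\ldots,J_s\subset\N$ be the sets of positions
at which they start, and put $J_0=\{0\}$. As these subwords have no period
at most $n/2$, distinct elements of each $J_i$ are more than $n/2$ apart.

Extending $U$ for ever in the preferred way gives an eventually periodic
sequence, whose preperiod and period sum to at most $p(n)$. Its
generating series $\pi_U(X)$ is a rational function, with
$h(\pi_U(z))=O(n)$. Put $U^j=w[j,j+n)$. The series
$\sum_{i<j}w_iX^i+X^j\pi_{U^j}(X)$ tend to $\sum_iw_iX^i$ as
$j\to\infty$, and their successive differences are
\[
X^j\bigl(w_j+X\pi_{U^{j+1}}(X)-\pi_{U^j}(X)\bigr).
\]
The bracket depends only on the word $w[j,j+n+1)$, and vanishes if this
word is preferred. Summing over $j$, we obtain at every small place
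\begin{equation}\label{eq:decomposition}
\sum_jw_jz^j-\xi=\sum_{i=0}^sc_{i,n}\sum_{j\in J_i}z^j.
\end{equation}
Here $c_{0,n}=\pi_{U^0}(z)-\xi$, and the other $c_{i,n}$ are the values
of the brackets at~$z$. They are elements of $K$ of height $O(n)$ which
do not depend on the place, and so they define elements $c_i\in\cK$.

List each $J_i$ in increasing order, starting with index~$0$. For each
$l$ such that the $l$th element exists and is $O(n)$ for almost all~$n$,
this element defines $g_{i,l}\in G$, with $\rho(g_{i,l})\ge l/2$. Thus
$F_i=\sum_lz^{g_{i,l}}$ is a sparse series. For almost all $n$, the
elements of $J_i$ which do not contribute to $F_i^{<t}$ are at least
$(t-1)n$. Hence, at a small place~$u$, the left hand side
of~\eqref{eq:decomposition} differs from the $n$th term of
$\sum_ic_iF_i^{<t}$ by at most $|z|_u^{(t-A)n}$ for almost all $n$, where
$A$ is independent of~$t$. The left hand side does not depend on~$n$, so
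\begin{equation}\label{eq:criterion}
\sum_jw_jz^j=\xi\ \text{ at }u\quad\iff\quad
\nu_u\Bigl(\sum_ic_iF_i^{<t}\Bigr)\to\infty\ \text{ as }t\to\infty.
\end{equation}

Choose a basis for the span of the $c_i$ over the field of fractions
of~$R$, and clear denominators. This gives $c_i=\sum_jr_{ij}b_j$, where
$r_{ij}\in R$ and the $b_j\in\cK$ are linearly independent over~$R$. The
series $E_j=\sum_ir_{ij}F_i$, expanded term by term, are sparse, and
$\ord\bigl(E_j^{<t}-\sum_ir_{ij}F_i^{<t}\bigr)\ge t-O(1)$. The conditions
in \eqref{eq:criterion} are therefore equivalent to
$\nu_u(\sum_jb_jE_j^{<t})\to\infty$. By Lemma~\ref{lem:lifting}, this
holds if and only if all the $E_j$ are null, a condition which does not
involve~$u$.
\end{proof}

\begin{theorem}\label{thm:complexity}
Let $\beta>1$ and $x\in[0,1]$ be algebraic. If $d_\beta(x)$ has low
complexity, then it is eventually periodic.
\end{theorem}
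\begin{proof}
We can discard the case in which $\beta$ is an integer and $x=1$. Put
$w=d_\beta(x)$, $K=\Q(\beta,x)$, $z=1/\beta$, and
\[
t_j=f_\beta^j(x)=\beta^jx-\sum_{i<j}w_i\beta^{j-1-i}\in K.
\]
At the place given by $K\subset\R$ we have $\sum_jw_jz^j=\beta x$. By
Lemma~\ref{lem:transfer}, the same is true at each of the finitely many
places $u$ with $|\beta|_u>1$. At these places
$t_j=\sum_iw_{j+i}z^{i+1}$, which is bounded independently of~$j$. At a
place with $|\beta|_u\le1$, the displayed formula gives
$|t_j|_u\le\max(1,|x|_u)$ if $u$ is non-archimedean, and $|t_j|_u=O(j+1)$
if it is archimedean. Therefore $h(t_j)=O(\log(j+2))$.

For infinitely many $n$ we have $p_w(n)=O(n)$, and so there are
$i<j=O(n)$ with $w[i,i+n)=w[j,j+n)$. Then $|t_i-t_j|\le\beta^{-n}$,
whereas $h(t_i-t_j)=O(\log n)$. For large $n$, Liouville's inequality
forces $t_i=t_j$, and so $\sigma^iw=\sigma^jw$.
\end{proof}

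\begin{remark}
Lemma~\ref{lem:transfer} also applies to expansions which are not greedy.
If $\beta$ is algebraic with $|\beta|>1$, and $w$ is any bounded integer
sequence of low complexity, then $\xi=\sum_jw_j\beta^{-j}$ is
transcendental or lies in $\Q(\beta)$. For if $\xi$ lies in a finite
Galois extension $K$ of $\Q(\beta)$, the lemma shows that the series
converges to $\xi$ at all the places conjugate to the given one. Hence
$\xi$ is fixed by $\operatorname{Gal}(K/\Q(\beta))$.
\end{remark}

\section{Application to $\beta$-expansions}\label{sec:application}

\subsection{Distances between bases}
\begin{lemma}\label{lem:distance}
Let $1<\beta<\gamma$.
\begin{enumerate}[a)]
\item If $w_\beta$ and $w_\gamma$ agree on their first $n\ge1$ digits,
  then $\gamma-\beta\le\gamma^{2-n}$.
\item If $k\ge3$, $\beta,\gamma\in\cX_k$, and the paths of $w_\beta$ and
  $w_\gamma$ separate at the frame $\omega$, then
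  $\gamma-\beta\ge k^{-8M(\omega)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $w=w_\beta$ and $w'=w_\gamma$. For a), let
$P(x)=\sum_{j<n}w_jx^{-j-1}$. Then $P(\beta)\le1$ and
$P(\gamma)\ge1-\gamma^{-n}$. As $w_0\ge1$, we have
$(\gamma-\beta)/\gamma^2\le1/\beta-1/\gamma\le P(\beta)-P(\gamma)\le\gamma^{-n}$.

For b), put $M=M(\omega)$, and let $n$ be the first index with
$w_n<w'_n$, so that $n<5M$ by Lemma~\ref{lem:frames}c). Let $w'=S(\bn)$.
Its path makes the move $\sR$ at $\omega$, so $n_0+1\le M$. Since $w'$ is
in the image of $\Lambda_{n_0}$, it does not contain $M+1$ consecutive
zeros. Let $F(x)=\sum_jw_jx^{-j-1}$. Using
$\sum_iw_{n+1+i}\gamma^{-i-1}\le1$, we obtain
\[
F(\beta)-F(\gamma)=\sum_j(w'_j-w_j)\gamma^{-j-1}\ge
\gamma^{-n-1}\sum_iw'_{n+1+i}\gamma^{-i-1}\ge k^{-6M-1}.
\]
The result follows because $|F'|\le k$ on $[2,\infty)$.
\end{proof}

\subsection{Algebraic bases}
\begin{defn}[$\cE$]
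Let $\cE$ be the set of $\beta>1$ for which $w_\beta$ is not eventually
periodic and has the form $\theta(S(\bn))$, where $\theta$ is a
substitution and $S(\bn)$ is an irrational infimax sequence over some
finite alphabet.
\end{defn}

\begin{theorem}\label{thm:main}\mbox{}
\begin{enumerate}[a)]
\item If $\beta>1$ is not in $\cE$, then $\DF_\ell(\beta)$ is a rational
  polytope for every $\ell\ge1$. Unless $w_\beta$ is eventually periodic,
  each $\DF_\ell$ is constant on a neighbourhood of~$\beta$.
\item Every element of $\cE$ is transcendental.
\item $\cE$ has packing dimension zero, and hence Hausdorff dimension
  zero.
\end{enumerate}
In particular, $\DF_\ell(\beta)$ is a rational polytope for every
algebraic $\beta>1$ and every $\ell\ge1$.
\end{theorem}
\begin{proof}
Part a) is Lemma~\ref{lem:sofic} together with
Theorem~\ref{thm:structure}.

If $\beta\in\cE$, then $d_\beta(1)=w_\beta$ is not eventually periodic,
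and has low complexity by Lemma~\ref{lem:low}.
Theorem~\ref{thm:complexity} with $x=1$ gives~b).

For c), fix $\delta>0$ and a substitution $\theta$ defined on $k'$ digits.
By Lemma~\ref{lem:frames}d), the sequences $\theta(S(\bn))$ have at most
$(4n)^{k'}$ prefixes of length~$n$. By Lemma~\ref{lem:distance}a), the
corresponding bases $\beta\ge1+\delta$ are covered, for each $n\ge2$, by
$(4n)^{k'}$ intervals of length $(1+\delta)^{2-n}$. They therefore form a
set of upper box dimension zero, and $\cE$ is contained in a countable
union of such sets.
\end{proof}

\subsection{The size of the non-polytope set}
Let $\cH_s$ denote Hausdorff measure with respect to the gauge
$h_s(t)=(\log(1/t))^{-s}$.

\begin{theorem}\label{thm:size}
Let $k\ge3$. Then $\cH_s(\cX_k)=\infty$ for $0<s<k$, and
$\cH_s(\cX_k)=0$ for $s\ge k$. Moreover, as $\epsilon\to0$, the set
$\cX_k$ can be covered by $O((\log(1/\epsilon))^k)$ intervals of
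length~$\epsilon$.
\end{theorem}
\begin{proof}
The last statement follows from Facts~\ref{facts}b) and
Lemmas~\ref{lem:frames}d) and~\ref{lem:distance}a). Identify $\cX_k$ with
the set of irrational paths, so that $\mu$ becomes a probability measure
on it. Let $\cX(\omega)$ be the set of bases whose paths pass
through~$\omega$. In what follows, $C$ denotes constants which depend
only on~$k$.

By Lemmas~\ref{lem:frames}b) and~\ref{lem:distance}a), $\cX(\omega)$ has
diameter at most $k^22^{-M(\omega)/2}$. So, when $M(\omega)$ is large,
\[
h_k(\operatorname{diam}\cX(\omega))\le CM(\omega)^{-k}\le
C\,\frac{m(\omega)}{M(\omega)}\,\mu(\omega).
\]
Fix $\epsilon>0$ and a large number~$T$. On each path select the first
frame, if there is one, with $M\ge T$ and $m/M<\epsilon$. The
corresponding sets $\cX(\omega)$ are disjoint, so their total $h_k$-cost
is at most $C\epsilon$. By Lemma~\ref{lem:typical} the remaining paths
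form a $\mu$-null set. They can therefore be covered by sets
$\cX(\omega)$ with $M(\omega)\ge T$ and $\sum\mu(\omega)<\epsilon$, again
at a cost of at most $C\epsilon$. Letting $T\to\infty$ and
$\epsilon\to0$ gives $\cH_k(\cX_k)=0$, and so $\cH_s(\cX_k)=0$ for all
$s\ge k$.

Now let $s<s'<k$. Since $\mu(\omega)\le m(\omega)^{-k}$,
Lemma~\ref{lem:typical} provides a number $T$ and a set
$\cX'\subset\cX_k$ with $\mu(\cX')>0$, along whose paths
$\mu(\omega)\le M(\omega)^{-s'}$ whenever $M(\omega)\ge T$. Let $I$ be an
interval of length $\delta<k^{-8T}$ which contains at least two points
of~$\cX'$, and let $\omega$ be the last frame common to the paths of all
the points of $I\cap\cX'$. Two of these paths separate at~$\omega$, so
Lemma~\ref{lem:distance}b) gives
$M(\omega)\ge\log(1/\delta)/(8\log k)>T$. Hence
\[
\mu(I\cap\cX')\le\mu(\omega)\le M(\omega)^{-s'}\le Ch_{s'}(\delta).
\]
As $\mu$ has no atoms, the mass distribution principle gives
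$\cH_{s'}(\cX_k)>0$. Therefore $\cH_s(\cX_k)=\infty$.
\end{proof}

\begin{remark}
The proof of Theorem~\ref{thm:main} uses the Subspace Theorem and
ultrafilters, and gives no explicit bound on the number of vertices of
$\DF_\ell(\beta)$ in terms of the degree and height of~$\beta$. The
critical logarithmic exponent has been determined here only for $\ell=1$.
\end{remark}

\end{document}
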